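# The mixing time of random walk on supercritical dynamical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider random walk on dynamical percolation on the torus $\mathbb Z_n^d$, where edges refresh at rate $\mu\le1$. Peres, Stauffer and Steif conjectured that for $p>p_c$ the walk mixes in time of order $n^2+1/\mu$. We prove this for all $d\ge2$ and all $p\in(p_c,1)$. The upper bound is quenched and holds from every initial environment. We deduce that the joint process of walker and environment has mixing time of order $n^2+(\log n)/\mu$, and that it has cutoff if and only if $\mu n^2=o(\log n)$. The main new estimate says that, however fast the walker moves relative to the environment, it is unlikely to be found where the environment is locally atypical.

## 1. Introduction

Let $V=\mathbb Z_n^d$, with edge set $E$, and put $N=n^d$ and $\Omega=\{0,1\}^E$. In *dynamical percolation* $(\eta_t)$, each edge refreshes independently at rate $\mu\in(0,1]$. It then becomes open with probability $p$ and closed otherwise. The walker $X_t$ crosses each open edge at its current position at rate $1/(2d)$. The *full system* $(X_t,\eta_t)$ is a Markov chain. It is reversible with respect to $\mathsf U\times\pi_p$, where $\mathsf U$ is uniform on $V$ and $\pi_p$ is Bernoulli product measure. We write $p_c$ and $\theta(p)$ for the critical value and the percolation probability on $\mathbb Z^d$.

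### Previous results

Peres, Stauffer and Steif [11] introduced the model and proved that the mixing time is of order $n^2/\mu$ for $p<p_c$. For $p>p_c$ they proved a lower bound of order $n^2+1/\mu$ for the walk, and conjectured that it is sharp (see also [7, 10]). To my knowledge, the best results towards the conjecture are the following.

- Peres, Sousi and Steif [10] proved a quenched upper bound $(\log n)^a(n^2+1/\mu)$, for some $a=a(d,p)$, assuming $\theta(p)>1/2$. For general $p>p_c$ they obtained this bound only for a weaker notion of mixing, at a randomised stopping time.
- Hermon and Sousi [6] proved the upper bound $O(n^2/\mu)$ for every $p\in(0,1)$.
- Gu, Jiang, Peres, Shi, Wu and Yang [5] proved that for $p>p_c$ and a stationary environment on $\mathbb Z^d$, the mean squared displacement is of order $t$, uniformly in $\mu$.

Olesker-Taylor and Sousi [9] treated the mean-field analogue, the supercritical dynamical Erdős–Rényi graph with sufficiently small $\mu$. They proved cutoff for the full system by showing that, from a typical environment, the walk mixes in time $1/\mu$ times an iterated logarithm. They point out that on the torus the case $\theta(p)\le1/2$ is open.

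### Results

Let $P_{s,t}(x,y)$ be the *quenched* transition probability of the walker from time $s$ to time $t$, given the whole trajectory of the environment. This matrix is doubly stochastic. With $\|\cdot\|$ denoting total variation distance, set
$$
\Delta_{\rm ann}(t)=\|\mathbb P_{0,\pi_p}(X_t\in\cdot)-\mathsf U\|,\qquad
\Delta_{\rm qu}(t)=\max_{x\in V,\ \eta_0\in\Omega}\mathbb E_{\eta_0}\|P_{0,t}(x,\cdot)-\mathsf U\|.
$$
The conjecture in [11] concerns $\Delta_{\rm ann}$. By convexity, $\Delta_{\rm ann}\le\Delta_{\rm qu}$. Put
$$t_*=n^2+1/\mu .$$

**Theorem 1.** *Let $d\ge2$ and $p\in(p_c,1)$. There are $c,C,n_0\in(0,\infty)$, depending only on $d$ and $p$, such that for all $n\ge n_0$, $\mu\in(0,1]$ and $t\ge0$,*
$$
c\,e^{-Ct/t_*}\le\Delta_{\rm ann}(t)\le\Delta_{\rm qu}(t)\le C\,e^{-ct/t_*}.
$$

Thus, for all sufficiently small $\varepsilon$, the $\varepsilon$-mixing time of the walk is of order $(n^2+1/\mu)\log(1/\varepsilon)$. This holds in both the annealed and the quenched sense, and from both the stationary and the worst initial environment.

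Let $t_{\rm mix}(\varepsilon)$ be the worst-case total variation mixing time of the full system. A sequence of such chains has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1/4)\to1$ for every $\varepsilon\in(0,1)$.

**Theorem 2.** *Let $d\ge2$, $p\in(p_c,1)$ and $\mu=\mu_n\in(0,1]$. As $n\to\infty$, the full system has relaxation time of order $n^2+1/\mu$, and*
$$t_{\rm mix}(1/4)\asymp n^2+\frac{\log n}{\mu}.$$
*It has cutoff if and only if $\mu n^2=o(\log n)$. In that case, for every $\varepsilon\in(0,1)$,*
$$
t_{\rm mix}(\varepsilon)=\frac{d\log n}{2\mu}+O_\varepsilon\Big(\frac1\mu\Big).
$$

We also remove the polylogarithmic factor from the exit time bound of [10].

**Corollary 3.** *On $\mathbb Z^d$, with $d\ge2$ and $p\in(p_c,1)$, the expected exit time from $[-r,r]^d$ is at most $C(d,p)(r^2+1/\mu)$, for every $r\ge1$ and every initial state.*

The key step is the next theorem, which holds for every $p$. Let $Q(b,k)$ be the $\ell^\infty$ ball of radius $k$ around $b$. Fix $\eta_0$. Call a family of functions $\phi_b:\Omega\to[0,1]$, $b\in V$, **$k$-rare at time $t$** if each $\phi_b$ depends only on the edges inside $Q(b,k)$ and
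$$\mathbb E_{\eta_0}\phi_b(\eta_t)\le k^{-\log k}.$$

**Theorem 4.** *Let $d\ge2$, $p\in(0,1)$ and $\alpha,T\ge1$. There is $k_0=k_0(d,p,\alpha,T)$ with the following property. For all $n\ge3$, $\mu\in(0,1]$, initial states $(x_0,\eta_0)$, times $t\le T/\mu$ and integers $k\ge k_0$, every family that is $k$-rare at time $t$ satisfies*
$$\mathbb E_{x_0,\eta_0}\,\phi_{X_t}(\eta_t)\le k^{-\alpha}.$$

The content of this bound is its uniformity in $\mu$. A union bound over the sites the walker can reach loses a power of $1/\mu$.

### Outline

As in [10, 5], we use the isoperimetry of the giant cluster at the times when the walker is in it. Instead of following one evolving set, we follow two walkers in the same environment. We show that they are simultaneously attached to the giant for a positive fraction of the time (Section 4). An energy estimate then forces their quenched laws to overlap (Section 5). This needs no condition on $\theta(p)$.

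Section 4 rests on Theorem 4, which is proved in Section 3. A walker in a large cluster is locally spread out, so it cannot concentrate on a sparse set of rare sites. To do so it must be cut off in a small cluster, by the closing of a bridge. A tiny piece that is cut off carries little mass, and cannot deliver that mass efficiently to a distant site (Lemma 5). Bridges that cut off larger pieces are few (Lemma 7). This argument fails only near events that are rare at a much larger scale, so we can use downward induction on the scale.

## 2. Notation and three lemmas

**In Sections 2–5 we rescale time so that edges refresh at rate $1$.** The walker then crosses each open edge at rate $\beta=1/(2d\mu)$. Given $\eta_0$, the law of $\eta_t$ is a product measure whose marginals $p_t(e)$ satisfy
$$
p_t(e)\ge p(1-e^{-t}),\qquad 1-p_t(e)\ge(1-p)(1-e^{-t}).\tag{1}
$$

Distances and diameters are in $\ell^\infty$. We write $\mathcal C_\eta(x)$ for the open cluster of $x$, and $|\mathcal C_\eta(x)|$ for its number of vertices. The configuration $\eta^e$ is $\eta$ with the edge $e$ closed. A *bridge* of a cluster is an open edge whose removal splits the cluster into two *sides*. We set
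$$\mathcal E_\eta(f)=\sum_{xy\text{ open in }\eta}(f(x)-f(y))^2 .$$
Constants $c,C$ may change from line to line. They never depend on $n$, $\beta$ or the initial state.

The first lemma is the "sharing tea" inequality of Gollin et al. [2]. We include its short proof.

**Lemma 5.** *For every trajectory of the environment, $P_{s,t}(x,b)\le 1/(1+|x-b|)$. Consequently, for nonempty $D\subseteq V$,*
$$
\sum_{x\in D}P_{s,t}(x,b)\le\min\Big\{1,\frac{|D|}{1+\operatorname{dist}(b,D)}\Big\}.
$$

*Proof.* Put $\rho(y)=|x-y|$ and $\Pi(S)=\prod_{y\in S}\frac{\rho(y)}{\rho(y)+1}$. Let $\mathcal K$ be the closed convex set of probability vectors $u$ with $u(S)\le1-\Pi(S)$ for all $S\subseteq V$. It contains the point mass at $x$.

For an edge $yz$, let $A_{yz}$ be the map that replaces $u(y)$ and $u(z)$ by their average. It changes $u(S)$ only if $S$ contains exactly one endpoint, say $y$. The new value is then $\frac12[u(S\setminus\{y\})+u(S\cup\{z\})]$. If $\rho(y)>0$, then
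$$
\Pi(S\setminus\{y\})+\Pi(S\cup\{z\})=\Pi(S)\Big(2+\frac1{\rho(y)}-\frac1{\rho(z)+1}\Big)\ge2\Pi(S).
$$
If $\rho(y)=0$, then $\Pi(S)=0$ and there is nothing to check. So $A_{yz}$ preserves $\mathcal K$.

The generator of the walk is $2\beta\sum_{e\text{ open}}(A_e-I)$, so $P_{s,t}$ is a convex combination of products of the $A_e$. Hence $P_{s,t}(x,\cdot)\in\mathcal K$, and we take $S=\{b\}$. The second claim also uses double stochasticity. ∎

**Lemma 6.** *Let $R\ge1$ be an integer. Run the walk from $y$ in a fixed configuration $\eta$ for time $R^4/\beta$. Its law gives each vertex mass at most $2/(|\mathcal C_\eta(y)|\wedge R)$.*

*Proof.* The law is $f=e^{-R^4\mathsf L}\mathbf 1_y$, where $\mathsf L\ge0$ is the graph Laplacian of $\eta$. By the spectral theorem, $\mathcal E_\eta(f)\le\sup_{\lambda\ge0}\lambda e^{-2R^4\lambda}\le R^{-4}$. So $f$ changes by at most $R^{-2}$ along each open edge.

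Put $j=|\mathcal C_\eta(y)|\wedge R$. Each $x\in\mathcal C_\eta(y)$ lies in an open tree with $j$ vertices, and $f\le1/j$ somewhere on that tree. Thus $f(x)\le1/j+jR^{-2}\le2/j$. ∎

**Lemma 7.** *Let $\eta$ have a product law under which every edge is closed with probability at least $\sigma>0$. Let $x\in V$, let $w\ge2$ be an integer, and put $m=|\mathcal C_\eta(x)|$. With probability at least $1-Cw^de^{-w}$ the following holds. If $m\ge w^{d+2}$, then at most*
$$Cm(\sigma w)^{-1/4}\sqrt{\log m}$$
*bridges of $\mathcal C_\eta(x)$ have at least $w$ vertices on both sides. Here $C=C(d)$.*

*Proof.* **Counting pivotal edges.** Fix a subgraph of the torus and a vertex $v$ in it. Let $A$ be the event that the cluster of $v$ in this subgraph has at least $w$ vertices, and let $Z$ be the number of open pivotal edges for $A$. We claim that
$$Z\le w,\qquad \mathbb EZ\le \zeta:=\sqrt{2dw/\sigma}.\tag{2}$$
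The first bound holds because every open pivotal edge lies in any open tree on $w$ vertices containing $v$.

The second is the O'Donnell–Servedio argument [8]. Decide $A$ by exploring the cluster of $v$, revealing at most $2dw$ edges. Let $I_e$ be the indicator that $e$ is revealed, and let $p_e$ be the probability that $e$ is open. The variable $\mathbf 1_A(1-I_e)$ does not depend on $\eta(e)$, so
$$
\mathbb EZ=\sum_e\mathbb E\Big[\mathbf 1_A\frac{\eta(e)-p_e}{1-p_e}\Big]
=\mathbb E\Big[\mathbf 1_A\sum_eI_e\frac{\eta(e)-p_e}{1-p_e}\Big].
$$
The last sum is the final value of a martingale with at most $2dw$ steps, each of conditional variance at most $1/\sigma$. Cauchy–Schwarz gives (2).

**Summing over the cluster.** For a bridge $e$ of $\mathcal C_\eta(x)$, let $D_e$ be the side not containing $x$. Define $Z_e$ as above, for the subgraph induced on $D_e$ and the endpoint of $e$ in $D_e$. We show that, with probability at least $1-Cw^de^{-w}$,
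$$\sum_{e\text{ bridge}}Z_e\le 2d\zeta m+Cw^{d+2}.\tag{3}$$

Colour the edges of the torus with at most $Cw^d$ colours, so that distinct edges of the same colour are at distance greater than $w$. Fix a colour. Explore the cluster of $x$ as follows, starting from $S=\{x\}$. While there is an unrevealed edge $uv$ with $u\in S$ and $v\notin S$, reveal one.

- If it is open and not of the chosen colour, add $v$ to $S$.
- If it is open and of the chosen colour, perform a *test*. Explore the cluster of $v$ in the subgraph induced on $Q(v,w)\setminus S$, record the value of $Z$ for this subgraph, and add this cluster to $S$.

After each step, every revealed edge has an endpoint in $S$, and every revealed open edge has both endpoints in $S$. So each test uses fresh edges, and the procedure ends with $S=\mathcal C_\eta(x)$. No edge of the chosen colour is revealed inside a test.

Consequently each bridge $e$ of the chosen colour triggers a test. At that moment $S\cap D_e=\emptyset$, so the recorded value is $Z_e$. The restriction to $Q(v,w)$ has no effect, since a connected set of $w$ vertices containing $v$ lies in that box.

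For a $[0,1]$-valued variable $\xi$ we have $\mathbb Ee^\xi\le e^{2\mathbb E\xi}$. By (2), $\exp\big(\sum_{\rm tests}(Z-2\zeta)/w\big)$ is therefore a supermartingale. Except with probability $e^{-w}$,
$$\sum_{\rm tests}Z\le2\zeta\cdot\#\{\text{tests}\}+w^2 .$$
Summing over colours gives (3), since the cluster has at most $dm$ edges.

**Chains of bridges.** Let $Y$ be the number of bridges with $|D_e|\ge w$; it suffices to bound $Y$. Give such a bridge the level $i=\lfloor|D_e|/w\rfloor\ge1$. Any two of the sets $D_e$ are nested or disjoint. A set of level $i$ cannot contain two disjoint sets of level $i$, and there are at most $m/(iw)$ maximal sets of level $i$. So the $Y$ bridges split into at most $(m/w)(1+\log m)$ chains, each consisting of nested sets of a single level.

If $D_{e'}\subsetneq D_e$ are in the same chain, then $|D_e\setminus D_{e'}|<w$, so $e'$ is counted by $Z_e$. If the chains have lengths $y_1,y_2,\dots$, it follows that $\sum_j\binom{y_j}2\le\sum_eZ_e$. By Cauchy–Schwarz and (3), when $m\ge w^{d+2}$,
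$$
Y^2\le\frac mw(1+\log m)\Big(m+2\sum_eZ_e\Big)\le\frac{Cm^2\log m}{\sqrt{\sigma w}}.\qquad∎
$$

## 3. Proof of Theorem 4

We may assume that $\alpha$ is an integer. In this section constants depend only on $d,p,\alpha,T$, and $k$ is large in terms of these. Fix $n$, $\beta$ and $(x_0,\eta_0)$. Let $a(k)$ be the supremum of $\mathbb E\phi_{X_t}(\eta_t)$ over all $t\le T$ and all families that are $k$-rare at time $t$.

We use the following scales, each a fixed power of $k$:
$$
\delta=k^{-(\alpha+d+2)},\quad w=\delta^{-6},\quad L=w^{2d+1},\quad r=L^4,\quad R=r^{d+1},\quad K=R^6 .
$$
Let $\phi$ be $k$-rare at time $t\le T$. We shall prove
$$
\mathbb E\phi_{X_t}(\eta_t)\le
\begin{cases}
k^{-\alpha}&\text{if }\beta t\le K^{d+1},\\
Ck^{-\alpha-1}+CL\,a(K)&\text{if }\beta t> K^{d+1}.
\end{cases}\tag{4}
$$

This implies the theorem. Indeed, for $k\ge k_0(d,p,\alpha,T)$, (4) shows that $a(K)\le K^{-\alpha}$ implies $a(k)\le k^{-\alpha}$. Iterating the map $k\mapsto K$, we eventually reach a scale at which the first case applies for all $t\le T$. Downward induction from that scale gives $a(k)\le k^{-\alpha}$.

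In the first case of (4), the expected number of jumps is at most $2dK^{d+1}$. Markov's inequality and a union bound over $Q(x_0,K^{d+2})$ give
$$\mathbb E\phi_{X_t}(\eta_t)\le 2d/K+CK^{d(d+2)}k^{-\log k}\le k^{-\alpha}.$$
From now on assume $\beta t>K^{d+1}$. Put $\tau=R^4/\beta$, so that $\tau\le tR^{-6d-2}$.

### Step 1. Averaging over the walker's cluster

For $g:V\times\Omega\to[0,2L]$, define
$$
\overline g(y,\eta)=\frac2{|\mathcal C_\eta(y)|\wedge R}\sum_{x\in\mathcal C_\eta(y)\cap Q(y,2R^5)}g(x,\eta).
$$
We claim that if $\overline g\le\gamma$ on a set $\mathcal R\subseteq V\times\Omega$, where $\gamma\ge0$, then for $s\ge\tau$,
$$
\mathbb Eg(X_s,\eta_s)\le\gamma+2L\,\mathbb P\big((X_s,\eta_s)\notin\mathcal R\big)+CL/R.\tag{5}
$$

Let $y=X_{s-\tau}$. Consider the event that, during $[s-\tau,s]$, no edge touching $Q(y,R^5)$ refreshes and the walker makes at most $R^5$ jumps. Its complement has probability at most $CR^{5d}\tau+2d/R\le C/R$.

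Condition on $y$ and on the whole environment, and suppose that no such refresh occurs. Trajectories with at most $R^5$ jumps then have the same probabilities as in the fixed configuration $\eta_s$. By Lemma 6, their contribution to the expectation of $g\mathbf 1_{\mathcal R}$ is at most
$$
\frac2{|\mathcal C_{\eta_s}(y)|\wedge R}\sum_{x\in\mathcal C_{\eta_s}(y)\cap Q(y,R^5)}(g\mathbf 1_{\mathcal R})(x,\eta_s).
$$
This is zero unless some $x'$ in the sum has $(x',\eta_s)\in\mathcal R$. In that case it is at most $\overline g(x',\eta_s)\le\gamma$. This proves (5).

### Step 2. The last exit from a large cluster

Fix an integer $\ell\in(L,2L]$, and call a cluster *large* if it has at least $\ell$ vertices. The walker's cluster can stop being large only when an edge closes. At any time fewer than $\ell$ edges can cause this, and each closes at rate $1-p\le1$.

While the walker's cluster is not large, the edges touching it refresh at total rate at most $4dL$. Between two such refreshes, the walker moves a distance at most $2L$. By Markov's inequality, from any state and over any time interval of length at most $T$,
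$$\mathbb P(\text{the cluster is never large, and the displacement exceeds }r)\le CL^2/r=CL^{-2}.\tag{6}$$

For $0\le s\le t$, define
$$
h_s(x,\eta)=\mathbb E_{x,\eta}\big[\phi_{X_{t-s}}(\eta_{t-s})\,;\ |X_{t-s}-x|\le r\big].
$$
There are three possibilities: the walker's cluster is large at time $t$; it is never large during $[0,t]$; or it stops being large for the last time at some $s\le t$. For the third, apply the strong Markov property at the successive exit times and integrate the exit rate. Together with (6), this gives
$$
\begin{aligned}
\mathbb E\phi_{X_t}(\eta_t)\le{}&\mathbb E\big[\phi_{X_t}(\eta_t);\,|\mathcal C_{\eta_t}(X_t)|>L\big]+h_0(x_0,\eta_0)+CL^{-2}\\
&+\int_0^t\mathbb E\sum_e\mathbf 1\big\{|\mathcal C_{\eta_s^e}(X_s)|<\ell\le|\mathcal C_{\eta_s}(X_s)|\big\}\big(h_s(X_s,\eta_s^e)+CL^{-2}\big)\,ds .
\end{aligned}
$$
A union bound gives $h_0(x_0,\eta_0)\le Cr^dk^{-\log k}\le1/L$. Now average over $\ell$. Set
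$$
\begin{gathered}
\kappa(j,m)=\tfrac1L\#\{\ell\in(L,2L]:j<\ell\le m\},\qquad
\psi(x,\eta)=\phi_x(\eta)\mathbf 1\{|\mathcal C_\eta(x)|>L\},\\
\Psi_s(x,\eta)=\sum_e\kappa\big(|\mathcal C_{\eta^e}(x)|,|\mathcal C_\eta(x)|\big)\,h_s(x,\eta^e).
\end{gathered}
$$
Then $0\le\Psi_s\le2L$, and
$$
\mathbb E\phi_{X_t}(\eta_t)\le \mathbb E\psi(X_t,\eta_t)+\int_0^t\mathbb E\Psi_s(X_s,\eta_s)\,ds+\frac CL.\tag{7}
$$

### Step 3. Regular states

We first enlarge $\phi$ to allow for the closing of one edge. If $t\ge L^{-2}$, put
$$\phi_b^+(\eta)=\max\{\phi_b(\eta),\ \max_e\phi_b(\eta^e)\}.$$
If $t<L^{-2}$, put $\phi_b^+=\phi_b$. Since $\mathbb E\phi_b(\eta_t^e)\le\mathbb E\phi_b(\eta_t)/(1-p_t(e))$, (1) shows that in both cases $\mathbb E\phi_b^+(\eta_t)\le Ck^dL^2k^{-\log k}$.

Define
$$\rho_{b,s}(\eta)=\mathbb E_\eta\,\phi_b^+(\eta_{t-s})\in[0,1].$$
This depends only on the edges in $Q(b,k)$, and $\mathbb E\rho_{b,s}(\eta_s)=\mathbb E\phi_b^+(\eta_t)$.

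Call $(y,\eta)$ *regular at time $s$* if the following hold, where $m=|\mathcal C_\eta(y)|$.

- **(R1)** $\sum_{b\in Q(y,3R^5)}\rho_{b,s}(\eta)\le k^{d+1}$.
- **(R2)** If $s\ge\delta$ and $L<m\le R$, then at most $\delta m$ bridges of $\mathcal C_\eta(y)$ have at least $w$ vertices on both sides.

Regularity depends only on the edges in $Q(y,K)$. We bound the probability that $(y,\eta_s)$ is not regular, for a fixed vertex $y$.

For (R1), split $Q(y,3R^5)$ into at most $Ck^d$ classes whose points are more than $2k$ apart. Within a class the variables $\rho_{b,s}(\eta_s)$ are independent, and their means sum to at most $1$. So the exponential of their sum has mean at most $e^2$. If (R1) fails, some class has sum at least $ck$. This has probability at most $Ck^de^{-ck}$.

For (R2), apply Lemma 7 with $\sigma=(1-p)\delta/2$, which (1) allows. We have $L\ge w^{d+2}$ and
$$C(\delta w)^{-1/4}\sqrt{\log R}=C\delta^{5/4}\sqrt{\log R}\le\delta .$$
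So (R2) fails with probability at most $Cw^de^{-w}$.

The sum of these two probabilities is at most $K^{-\log K}$, because $K$ is a fixed power of $k$. The indicators of irregularity therefore form a $K$-rare family at time $s$, and
$$\mathbb P\big((X_s,\eta_s)\text{ is not regular at time }s\big)\le a(K).\tag{8}$$

### Step 4. The contribution of regular states

If $(y,\eta)$ is regular at time $t$, then $\overline\psi(y,\eta)\le2k^{d+1}/L$, because $\phi_b\le\rho_{b,t}$. By (5) and (8),
$$\mathbb E\psi(X_t,\eta_t)\le Ck^{-\alpha-1}+2L\,a(K).\tag{9}$$
If $t<L^{-2}$, the integral in (7) is at most $2/L$, and (4) follows. So assume $t\ge L^{-2}$.

Run the environments started from $\eta$ and from $\eta^e$ with the same refreshes. At every time, the second is either equal to the first or obtained from it by closing $e$. Hence
$$\mathbb E_{\eta^e}\phi_b(\eta_{t-s})\le\rho_{b,s}(\eta).$$
Lemma 5 holds for every trajectory of the environment. So for any edge $e$ and nonempty $D\subseteq V$,
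$$
\sum_{x\in D\cap Q(y,2R^5)}h_s(x,\eta^e)\le\sum_{\substack{b\in Q(y,3R^5)\\ \operatorname{dist}(b,D)\le r}}\rho_{b,s}(\eta)\min\Big\{1,\frac{|D|}{1+\operatorname{dist}(b,D)}\Big\}.
$$

Let $(y,\eta)$ be regular at time $s$, and put $m=|\mathcal C_\eta(y)|$. Only bridges contribute to $\Psi_s$. Apply the last inequality to both sides of every bridge, and then use (R1). This gives
$$
\overline{\Psi_s}(y,\eta)\le\frac{2k^{d+1}}{m\wedge R}\max_b\Sigma_b,\qquad
\Sigma_b=\sum_{D:\ \operatorname{dist}(b,D)\le r}\kappa(|D|,m)\min\Big\{1,\frac{|D|}{1+\operatorname{dist}(b,D)}\Big\},
$$
where $D$ ranges over the sides of the bridges of $\mathcal C_\eta(y)$. There are fewer than $m$ bridges. We bound $\Sigma_b$ in four cases.

1. If $m\le L$, then $\Sigma_b=0$.
2. Suppose $m>R$. A contributing side has $|D|<2L$, so its bridge lies in $Q(b,r+2L)$. Thus $\Sigma_b\le Cr^d\le C\delta R$.
3. If $L<m\le R$ and $s<\delta$, we use $\Sigma_b\le2m$.
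4. Suppose $L<m\le R$ and $s\ge\delta$. By (R2), the bridges with at least $w$ vertices on both sides contribute at most $2\delta m$. Every other bridge has a small side, with fewer than $w$ vertices, and a large side.
   - Each large side has $\kappa(|D|,m)\le w/L\le1/w$.
   - Each small side at distance more than $w^2$ from $b$ contributes at most $1/w$.
   - At most $Cw^{2d}\le Cm/w$ small sides are within distance $w^2$ of $b$.

   Altogether, $\Sigma_b\le2\delta m+Cm/w\le C\delta m$.

Thus $\overline{\Psi_s}\le Ck^{d+1}(\delta+\mathbf 1_{s<\delta})$ on regular states. Use (5) and (8) for $s\ge\tau$, and $\Psi_s\le2L$ for $s<\tau$. We obtain
$$
\int_0^t\mathbb E\Psi_s(X_s,\eta_s)\,ds\le2L\tau+Ck^{d+1}\delta+CL\,a(K)+CL/R\le Ck^{-\alpha-1}+CL\,a(K).
$$
With (7) and (9), this proves (4), and hence Theorem 4. ∎

## 4. Two walkers reach the giant cluster

From now on $p\in(p_c,1)$. We use three known facts about Bernoulli bond percolation on $\mathbb Z^d$, $d\ge2$, with parameter $q>p_c$.

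- **(P1)** With positive probability, the origin lies in an infinite open path within the half-space $\{x_1\ge0\}$. See [4] and [3, Chapter 7].
- **(P2)** With probability at least $1-Ce^{-c\sqrt j}$, the configuration restricted to $[-j,j]^d$ has a cluster of diameter $2j$ and no other cluster of diameter at least $\sqrt j$. See [3, §7.4], [13] together with [4] for $d\ge3$, and [1] for $d=2$.
- **(P3)** With probability tending to $1$ as $j\to\infty$, the largest cluster $G$ in $[-j,j]^d$ has $|G|\ge cj^d$, and every connected $S\subseteq G$ with $C(\log j)^{d/(d-1)}\le|S|\le|G|/2$ satisfies $|\partial S|\ge c|S|^{1-1/d}$. Here $\partial S$ is the set of open edges from $S$ to $G\setminus S$. The size bound is in [13, 1]. The isoperimetric inequality is [12, Corollary 1.4].

Let $X$ and $X'$ be two walkers in the same environment, conditionally independent given its trajectory.

**Proposition 8.** *There are constants $T>1$, $c_1,c,C,n_0$, depending only on $d$ and $p$, such that the following holds for $n\ge n_0$ and every $\eta_0$. For $t\in[T-1,T]$ there are random sets $G_t\subseteq G_t^+\subseteq V$, determined by $\eta_0$, $\eta_t$ and independent auxiliary randomness, with these properties.*

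*(i) Either both sets are empty, or $|G_t|\ge cN$ and*
$$
\sum_{x\in G_t^+}f(x)^2\le C\big(|\operatorname{supp}f|^{2/d}+\log^4n\big)\,\mathcal E_{\eta_t}(f)\tag{10}
$$
*for every $f:V\to[0,\infty)$ with $|\operatorname{supp}f\cap G_t|\le\frac23|G_t|$.*

*(ii) For all starting points of the two walkers, $\mathbb P(X_t\in G_t^+,\ X_t'\in G_t^+)\ge c_1$.*

*Proof.* Choose $t_0$ with $q:=p(1-e^{-t_0})>p_c$, and put $T=t_0+2$. Attach an independent uniform variable to each edge. For $t\in[t_0,T]$, use these variables to retain each open edge of $\eta_t$ with probability $q/p_t(e)$. The resulting configuration $\omega_t\le\eta_t$ has law $\pi_q$. Given $\eta_t$, it is independent of the walkers.

**Good vertices.** For $j\le n/3$, identify $Q(x,j)$ with a box in $\mathbb Z^d$ and define two events.

- $A(x,j)$: the property in (P2) holds for $\omega_t$ in $Q(x,j)$.
- $B(x,j)$: inside $Q(x,j)$, either $x$ is not $\eta_t$-connected to the boundary of the box, or $x$ is $\eta_t$-connected to an $\omega_t$-open path of diameter at least $\sqrt j$.

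We claim that $\mathbb P(B(x,j)^c)\le Ce^{-c\sqrt j}$. Put $a=\lceil\sqrt j\rceil$, and reveal $(\eta_t,\omega_t)$ successively in the boxes $Q(x,i(a+1))$, $i=0,1,\dots$. Suppose $x$ is $\eta_t$-connected within the current box to a boundary vertex. Choose such a vertex and an edge leading from it out of the box. By (P1), with conditional probability at least $c$, this edge is $\omega_t$-open and continues into an $\omega_t$-open path reaching distance $a$ in the half-space beyond. This event is determined by the next box, and it implies $B(x,j)$. There are $\lfloor j/(a+1)\rfloor$ trials, which proves the claim.

For a power of two $j\le\sqrt n$, call $x$ *$j$-good* if $A(x,i)\cap B(x,i)$ holds for all powers of two $i\in[j,\sqrt n]$. For large $i$, the functions
$$\phi_b(\eta)=\mathbb P\big(A(b,i)^c\cup B(b,i)^c\mid\eta_t=\eta\big)$$
form an $i$-rare family at time $t$. Apply Theorem 4 and sum over $i$. For every $\alpha\ge1$ and $t\in[t_0,T]$, we get
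$$
\mathbb P(X_t\text{ or }X_t'\text{ is not }j\text{-good})\le C_\alpha j^{-\alpha}.\tag{11}
$$

If $x$ is $j$-good, the large clusters given by the events $A(x,i)$ are nested. Let $H(x)$ be the last of them. It has the following properties.

- (a) $H(x)$ is an $\omega_t$-connected subset of $Q(x,\sqrt n)$, has diameter at least $\sqrt n$, and meets $Q(x,j)$.
- (b) If $|\mathcal C_{\eta_t}(x)|>(2j+1)^d$, then $x$ is $\eta_t$-connected to $H(x)$ inside $Q(x,j)$.

**Attaching the walkers.** Fix a power of two $j_0$ for which the right side of (11), with $\alpha=1$, is at most $1/2$. Put $J=2dj_0$. Let $j\ge j_0$ be a power of two, to be chosen, and put $v=(2j+1)^d+1$. Assume $n\ge v^2$.

Let $\xi_t$ be the least number of closed edges of $\eta_t$ that must be opened so that both walkers lie in clusters with at least $v$ vertices. By (a), applied with $j_0$,
$$\mathbb P(\xi_t\le J)\ge1/2\qquad\text{for }t\in[t_0,T].$$

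Jumps of the walkers do not change $\xi_t$, because they follow open edges. When $\xi_t>0$, it decreases at rate at least $p$. It increases at rate at most $2v$: after opening an optimal set of edges, choose for each walker a tree on $v$ vertices containing it, and note that an increase requires an edge of one of these trees to close.

Thin the downward jumps so that they have rate exactly $p$, adding dummy events when $\xi_t=0$. Add dummy events to the upward jumps so that they have rate exactly $2v$. This yields two independent Poisson processes. Suppose that $\xi_{t-1/v}\le J$, and that during $(t-1/v,t]$ the first process has at least $J$ points and the second has none. Then $\xi_t=0$. Hence, for $t\in[T-1,T]$,
$$
\mathbb P(\xi_t=0)\ge\tfrac12e^{-2}\,\mathbb P\big(\mathrm{Poisson}(p/v)\ge J\big)\ge c_0v^{-J},
$$
where $c_0>0$ does not depend on $j$.

Now take $\alpha=dJ+1$ in (11), and fix $j$ so large that $C_\alpha j^{-\alpha}\le c_2:=\frac12c_0v^{-J}$. Then
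$$
\mathbb P(\xi_t=0\text{ and both walkers are at }j\text{-good vertices})\ge c_2 .\tag{12}
$$
The numbers $j$, $v$ and $c_2$ depend only on $d$ and $p$.

**The sets.** Let $z$ be an independent uniform vertex, and put $\Lambda=Q(z,\lfloor n/3\rfloor)$. With probability $1-o(1)$, the properties in (P2) and (P3) both hold for $\omega_t$ in $\Lambda$. If they do, let $G_t$ be the largest $\omega_t$-cluster in $\Lambda$, and let $G_t^+$ be the set of vertices joined to $G_t$ by an $\eta_t$-open path of length at most $v$. Otherwise, let both sets be empty.

For large $n$, a nonempty $G_t$ is the only $\omega_t$-cluster in $\Lambda$ of diameter at least $\sqrt n$. Given everything except $z$, the box $\Lambda$ contains both $Q(X_t,\sqrt n)$ and $Q(X_t',\sqrt n)$ with probability at least $4^{-d}$. Indeed, each coordinate of $z$ must lie in two given arcs of length $(2/3-o(1))n$. By (a), (b) and (12), the probability in (ii) is at least $4^{-d}c_2-o(1)$. This proves (ii).

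For (i), suppose $G_t\ne\emptyset$. Every $S\subseteq G_t$ with $|S|\le\frac23|G_t|$ satisfies
$$|S|\le C(|S|^{1/d}+\log^2n)\,|\partial S|.$$
If $|S|\le|G_t|/2$, this follows by applying (P3) to the large components of $S$, and noting that each small component has at least one boundary edge. Otherwise, apply that case to $G_t\setminus S$.

Apply this inequality to the level sets of $f^2$ in $G_t$. With $I=C(|\operatorname{supp}f|^{1/d}+\log^2n)$, Cauchy–Schwarz gives
$$
\sum_{G_t}f^2\le I\sum_{xy\text{ edge of }G_t}|f(x)^2-f(y)^2|\le I\,\mathcal E_{\eta_t}(f)^{1/2}\Big(4d\sum_{G_t}f^2\Big)^{1/2}.
$$
This is (10) with $G_t$ in place of $G_t^+$. Finally, join each vertex of $G_t^+$ to $G_t$ by an open path of length at most $v$. Each vertex and each edge lies on a bounded number of these paths. Hence $\sum_{G_t^+}f^2\le C\sum_{G_t}f^2+C\mathcal E_{\eta_t}(f)$, and (10) follows. ∎

## 5. The upper bound in Theorem 1

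Fix $x,x',\eta_0$, and put $u_t=P_{0,t}(x,\cdot)$ and $u_t'=P_{0,t}(x',\cdot)$. Consider $M$ consecutive time blocks of length $T$, with $M$ to be chosen. In the last unit of each block, define $G_t$ and $G_t^+$ by Proposition 8. For this, treat the environment at the start of the block as the initial configuration, and use fresh auxiliary randomness. At all other times let both sets be empty.

The sets do not depend on the walkers. So the Markov property and Proposition 8(ii) give
$$
\mathbb E\int_0^{MT}u_t(G_t^+)\,u_t'(G_t^+)\,dt\ge c_1M.\tag{13}
$$

Put $\epsilon=c_1/(16T)$. Say that $u_t$ is *spread* if $u_t>\epsilon/N$ at more than $\frac23|G_t|$ vertices of $G_t$. We claim that, for every realisation,
$$
\int_0^{MT}\mathbf 1\{u_t\text{ is not spread}\}\,u_t(G_t^+)\,dt\le2\epsilon MT+C_1n^2/\beta,\tag{14}
$$
with $C_1=C_1(d,p)$.

For $\lambda\ge\epsilon/N$, let $\varphi(y)=\min\{(y-\lambda)_+,\lambda\}$ and $\Phi(y)=\int_0^y\varphi$. Then $0\le\Phi(y)\le\lambda y$. Put $f_t=\varphi(u_t)$. Since $\varphi$ is nondecreasing and $1$-Lipschitz, the forward equation gives, between refreshes,
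$$
\frac d{dt}\sum_y\Phi(u_t(y))=-\beta\sum_{yz\text{ open}}(u_t(y)-u_t(z))(f_t(y)-f_t(z))\le-\beta\,\mathcal E_{\eta_t}(f_t).
$$
As $u_t$ is continuous in $t$, it follows that
$$\int_0^\infty\mathcal E_{\eta_t}(f_t)\,dt\le\lambda/\beta .$$

Also $|\operatorname{supp}f_t|\le1/\lambda$. If $u_t$ is not spread, then (10) applies to $f_t$, and
$$
u_t\big(G_t^+\cap\{2\lambda\le u_t<4\lambda\}\big)\le\frac4\lambda\sum_{G_t^+}f_t^2\le\frac C\lambda\big(\lambda^{-2/d}+\log^4n\big)\mathcal E_{\eta_t}(f_t).
$$
The time integral of the right side is at most $C(\lambda^{-2/d}+\log^4n)/\beta$. Summing over $\lambda=2^i\epsilon/N\le1$, $i\ge0$, gives at most $C(n^2+\log^5n)/\beta\le C_1n^2/\beta$. The remaining vertices have $u_t<2\epsilon/N$, so they carry total mass at most $2\epsilon$. This proves (14). The same bound holds for $u'$.

Let $\mathcal B$ be the event that $u_t$ and $u_t'$ are both spread at some common time $t\le MT$. By (13) and (14),
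$$c_1M\le4\epsilon MT+2C_1n^2/\beta+MT\,\mathbb P(\mathcal B).$$
Choose $M=\lceil8C_1n^2/(c_1\beta)\rceil$. Then $\mathbb P(\mathcal B)\ge c_1/(2T)$.

When both laws are spread, both exceed $\epsilon/N$ on a common set of at least $|G_t|/3\ge cN$ vertices. So $\|u_t-u_t'\|\le1-c\epsilon$ at that time, and this distance is nonincreasing in $t$. Define
$$
\overline\Delta(t)=\max_{x,x',\eta_0}\mathbb E_{\eta_0}\|P_{0,t}(x,\cdot)-P_{0,t}(x',\cdot)\|.
$$
We have shown that $\overline\Delta(MT)\le1-c_3$ for some $c_3=c_3(d,p)>0$.

The function $\overline\Delta$ is submultiplicative. To see this, condition on the environment up to time $s$, and let $\Gamma$ be an optimal coupling of $u_s$ and $u_s'$. Then
$$
\|u_{s+t}-u_{s+t}'\|\le\sum_{y\ne y'}\Gamma(y,y')\,\|P_{s,s+t}(y,\cdot)-P_{s,s+t}(y',\cdot)\|.
$$
By the Markov property of the environment, the conditional mean of the right side is at most $\|u_s-u_s'\|\,\overline\Delta(t)$.

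Hence $\overline\Delta(t)\le(1-c_3)^{\lfloor t/(MT)\rfloor}$. Since $\mathsf UP_{0,t}=\mathsf U$, we also have $\mathbb E_{\eta_0}\|P_{0,t}(x,\cdot)-\mathsf U\|\le\overline\Delta(t)$. In the original units, the time $MT$ becomes
$$\frac{MT}\mu\le\frac{C(1+n^2/\beta)}\mu\le Ct_* .$$
This proves the upper bound in Theorem 1. ∎

## 6. The lower bound, the full system and exit times

We now return to the original time scale.

**The lower bound in Theorem 1.** The order of the lower bound on the mixing time is due to [11]. The following spectral argument gives the exponential form.

Let $\mathcal L$ be the generator of the full system, which is self-adjoint in $L^2(\mathsf U\times\pi_p)$. Let $\chi(x,\eta)=e^{2\pi ix_1/n}$. By translation invariance and Jensen's inequality for the spectral measure,
$$
\mathbb E_{0,\pi_p}\chi(X_t,\eta_t)=\langle\chi,e^{t\mathcal L}\chi\rangle\ge e^{t\langle\chi,\mathcal L\chi\rangle}\ge e^{-Ct/n^2}.
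$$
Since $|\chi|=1$ and $\chi$ has mean zero under $\mathsf U$,
$$\Delta_{\rm ann}(t)\ge\tfrac12e^{-Ct/n^2}.\tag{15}$$

Next let $g(x,\eta)=\sqrt N(\mathbf 1_{x=0}-1/N)$, and put
$$F(t)=\mathbb P_{0,\pi_p}(X_t=0)-1/N=\langle g,e^{t\mathcal L}g\rangle .$$
This is the Laplace transform of a measure on $[0,\infty)$ of mass at most $1$. With probability at least $(1-p)^{2d}e^{-2d}$, the origin is isolated throughout $[0,1/\mu]$. So $F(1/\mu)\ge c$ for large $n$. By monotonicity and Hölder's inequality,
$$\Delta_{\rm ann}(t)\ge F(t)\ge F(t+1/\mu)\ge F(1/\mu)^{1+\mu t}\ge ce^{-C\mu t}.$$
Since $\min\{n^{-2},\mu\}\le2/t_*$, this bound and (15) complete the proof of Theorem 1. ∎

**Proof of Theorem 2.** Let $\Delta_{\rm full}(t)$ and $\Delta_{\rm env}(t)$ be the worst-case distances to equilibrium of the full system and of the environment. By convexity, the law of $(X_t,\eta_t)$ is within $\Delta_{\rm qu}(t)$ of the product of $\mathsf U$ and the law of $\eta_t$. Therefore
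$$
\max\{\Delta_{\rm env},\Delta_{\rm ann}\}\le\Delta_{\rm full}\le\Delta_{\rm env}+\Delta_{\rm qu}.\tag{16}
$$

The environment is a product of $dN$ two-state chains, so the $L^2$ bound gives
$$4\Delta_{\rm env}(t)^2\le(1+Ce^{-2\mu t})^{dN}-1 .\tag{17}$$
From the all-open configuration, the mean number of open edges exceeds its equilibrium value by $(1-p)dNe^{-\mu t}$. The variance is at most $dN$ under both laws. Chebyshev's inequality gives
$$\Delta_{\rm env}(t)\ge1-Ce^{2\mu t}/N.\tag{18}$$

The spectral gap of the full system equals $-\lim_{t\to\infty}t^{-1}\log\Delta_{\rm full}(t)$. By (16), (17) and Theorem 1, it is of order $1/t_*$.

Combining (15)–(18) with Theorem 1 gives, for every $\varepsilon\in(0,1)$,
$$
\max\Big\{\frac{d\log n-C_\varepsilon}{2\mu},\ cn^2\log\frac1{2\varepsilon}\Big\}\le t_{\rm mix}(\varepsilon)\le\max\Big\{\frac{d\log n+C_\varepsilon}{2\mu},\ Ct_*\log\frac2\varepsilon\Big\}.
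$$
Taking $\varepsilon=1/4$ gives the order of the mixing time.

If $\mu n^2=o(\log n)$, then $t_*=o((\log n)/\mu)$. The first term on each side then dominates, which gives cutoff with the stated location and window.

Otherwise $\mu n^2\ge a\log n$ along a subsequence, for some $a>0$. Along it, $t_{\rm mix}(1/4)\le C_an^2$, whereas $t_{\rm mix}(\varepsilon)\ge cn^2\log(1/(2\varepsilon))$. For a small fixed $\varepsilon$ the ratio stays above $2$, so there is no cutoff. ∎

**Proof of Corollary 3.** We may assume that $r$ is an integer. Until the walker exits $[-r,r]^d$, we can identify it with the walker on the torus of side $n=\max\{n_0,10r\}$. The box has $\mathsf U$-measure less than $1/4$. By Theorem 1, from every state the walker exits within time $C(r^2+1/\mu)$ with probability at least $1/2$. The Markov property gives the bound on the mean. ∎
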